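# Manin's conjecture for rational and semi-integral points on varieties with a dense unipotent orbit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count rational, Darmon, Campana and more general semi-integral points of bounded height on equivariant compactifications of homogeneous spaces of unipotent groups over number fields. The height comes from any big line bundle. For vector groups, this removes the rigidity hypothesis from Ito's theorem on Darmon points. For rational points, it removes the bi-equivariance hypothesis from the theorem of Shalika and Tschinkel.

## 1. Introduction

### 1.1. Previous results

For equivariant compactifications of $\mathbb G_a^n$, Manin's conjecture is a theorem of Chambert-Loir and Tschinkel [CT1]. On these varieties, Pieropan, Smeets, Tanimoto and Várilly-Alvarado [PSTV] counted klt Campana points when the adjoint divisor is rigid, and in the non-rigid case under additional technical assumptions. Ito [I, Theorem 1.1] counted Darmon points when the adjoint divisor is rigid. Moerman [M1] formulated a conjecture for general multiplicity conditions and proved it for split toric varieties over $\mathbb Q$ [M2].

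For non-commutative unipotent groups, Shalika and Tschinkel [ST] proved Manin's conjecture for *bi-equivariant* compactifications. Xiao [X] counted Campana points on bi-equivariant compactifications of the Heisenberg group. When the group acts on one side only, the height lacks the two-sided invariance used in these proofs; see [TT]. Special families, such as flag varieties [FMT], are known by other methods. To my knowledge, the general one-sided case was open.

### 1.2. The main theorem

Let $F$ be a number field with adele ring $\mathbb A$. At a finite place $v$, let $\mathcal O_v$ be the valuation ring, $\varpi$ a uniformizer, and $k_v$ the residue field, of size $q=q_v$. Haar measures on $F_v$ are self-dual for the standard character $\psi=\prod\psi_v$ of $\mathbb A/F$.

Let a unipotent $F$-group $G$ act on the right on a smooth projective variety $X$ of dimension $n\ge1$, with a dense open orbit
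$$U=x_0G\cong G_0\backslash G,\qquad x_0\in U(F).$$
Assume that $X\setminus U=\bigcup_{\alpha\in\mathcal A}D_\alpha$ has strict normal crossings. The $D_\alpha$ are irreducible over $F$, but need not be geometrically irreducible. The variety $U$ is an affine space. Let $\omega$ be a nowhere vanishing top form on it, and write $\operatorname{div}\omega=-\sum\rho_\alpha D_\alpha$.

Let $L=\mathcal O(\sum\lambda_\alpha D_\alpha)$ be a big line bundle, with canonical section $s_L$. We have $\lambda_\alpha,\rho_\alpha\ge1$ by Lemma 4. Give $L$ an adelic metric, that is, continuous metrics induced by a model at almost all places. Put $H_v=\|s_L\|_v^{-1}$ and $H=\prod_vH_v$.

A **type** is a pair $\sigma=(e,Z)$, where $0\ne e\in\mathbb Z_{\ge0}^{\mathcal A}$ and $Z$ is an irreducible component of $\bigcap_{e_\alpha>0}D_\alpha$. Let $F_\sigma$ be the algebraic closure of $F$ in $F(Z)$, and put
$$\lambda(\sigma)=\sum e_\alpha\lambda_\alpha,\qquad \mu(\sigma)=\sum e_\alpha(\rho_\alpha-1).$$
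At a place of good reduction, each $x\in U(F_v)\setminus U(\mathcal O_v)$ has a type: $e_\alpha$ is its intersection multiplicity with $D_\alpha$, and $Z$ is the component on which its reduction lies.

Fix a non-empty set $\mathfrak M$ of types. An **$\mathfrak M$-weight** is a product $\delta=\prod_v\delta_v$ of bounded continuous functions $\delta_v:U(F_v)\to\mathbb R_{\ge0}$ with the following property. For almost all $v$, the function $\delta_v$ is the indicator of the points that are integral or have type in $\mathfrak M$. Define
$$a=\sup_{\sigma\in\mathfrak M}\frac{1+\mu(\sigma)}{\lambda(\sigma)}.$$
Our only hypothesis on $\mathfrak M$ is
$$\kappa_\alpha:=a\lambda_\alpha-\rho_\alpha+1>0\quad\text{for all }\alpha. \tag{1}$$
It holds automatically if $\mathfrak M$ is *proper*, meaning that for each $\alpha$ it contains a type with $e$ supported on $\{\alpha\}$.

Call $\sigma\in\mathfrak M$ **critical** if it attains the supremum. In §2 we show that the set $\mathfrak C$ of critical types is finite and non-empty. We also attach to it an equivariant fibration $\pi:U\to W=P\backslash G$. Its fibres $U_w$ carry the forms $\omega_w=\omega/\pi^*\omega_W$, where $\omega_W$ is a volume form on $W$. Put
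$$b=\#\mathfrak C,\qquad 
\Theta=\frac1{a(b-1)!}\prod_{\sigma\in\mathfrak C}\frac{\operatorname{Res}_{s=1}\zeta_{F_\sigma}(s)}{\lambda(\sigma)},\qquad
\Lambda_v=\prod_{\sigma\in\mathfrak C}\ \prod_{\mathfrak p\mid v\text{ in }F_\sigma}\Big(1-\frac1{N\mathfrak p}\Big),$$
with $\Lambda_v=1$ for archimedean $v$.

**Theorem 1.** *Assume (1). For every $\mathfrak M$-weight $\delta$,*
$$\sum_{x\in U(F),\ H(x)\le B}\delta(x)=\big(c(\delta)+o(1)\big)B^a(\log B)^{b-1}\qquad(B\to\infty),$$
*where*
$$c(\delta)=\Theta\sum_{w\in W(F)}\ \prod_v\Lambda_v\int_{U_w(F_v)}\delta_vH_v^{-a}\,|\omega_w|_v. \tag{2}$$
*The sum and the products converge. Moreover, $c(\delta)>0$ if and only if $\delta(x)>0$ for some $x\in U(F)$.*

Since finitely many $\delta_v$ are arbitrary, this is also an equidistribution theorem.

### 1.3. Consequences

Fix integers $m_\alpha\ge1$, a finite set $S_0$ of places containing the archimedean ones, and any proper model of $X$ over $\mathcal O_{F,S_0}$. For $v\notin S_0$, let $e_\alpha$ be the intersection multiplicity of a point with the closure of $D_\alpha$. A point of $U(F)$ is

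- a *Darmon point* if, at every $v\notin S_0$, we have $m_\alpha\mid e_\alpha$ for all $\alpha$;
- a *Campana point* if, at every $v\notin S_0$, each $e_\alpha$ is zero or at least $m_\alpha$;
- a *weak Campana point* if, at every $v\notin S_0$, the sum $\sum e_\alpha/m_\alpha$ is zero or at least $1$. Here we take all $m_\alpha\ge2$.

**Corollary 2.** *Choose one of these conditions, and suppose that it is locally satisfiable at every $v\notin S_0$. The number of such points in $U(F)$ of height at most $B$ is asymptotic to $cB^a(\log B)^{b-1}$, with $c>0$ given by (2) and*
$$a=\max_\alpha\frac{\rho_\alpha-1+1/m_\alpha}{\lambda_\alpha}.$$
*Let $\mathcal A_0$ be the set of $\alpha$ attaining this maximum. For Darmon and Campana points, $b=\#\mathcal A_0$, and $\pi$ is birationally the Iitaka fibration of*
$$\Delta=aL+K_X+\sum(1-1/m_\alpha)D_\alpha.$$
*For weak Campana points, $b$ is the number of types with $e$ supported in $\mathcal A_0$ and $\sum e_\alpha/m_\alpha=1$.*

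These are the exponents predicted in [M1]. Local satisfiability is clearly necessary, and it is automatic at almost all places. Ito's theorem is the case of Darmon points with $U=G=\mathbb G_a^n$, smooth metrics and $\Delta$ rigid. In that case $W$ is a point.

**Corollary 3.** *Let $Y$ be any projective $F$-variety of positive dimension with a dense orbit $U=x_0G$ of a unipotent group. Let $L$ be a big, adelically metrized line bundle on $Y$. Then*
$$\#\{x\in U(F):H(x)\le B\}\sim cB^a(\log B)^{b-1},\qquad c>0,$$
*where $a,b$ are the Batyrev–Manin invariants of $L$ on a resolution of $Y$. If $Y$ is smooth and $L=-K_Y$, then $a=1$, $b=\operatorname{rk}\operatorname{Pic}Y$, and $c$ is Peyre's constant [P].*

This covers all one-sided compactifications of unipotent groups. It also covers all Schubert varieties of split reductive groups and their Bott–Samelson resolutions.

We obtain no error term. The log-anticanonical counts of integral and non-klt points in [CT3, PSTV] fall outside (1) and are not treated here.

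### 1.4. Method

We do not continue the height zeta function. We prove instead that adelic height balls equidistribute on the compact quotient $P(F)\backslash P(\mathbb A)$. Finitely many places are used to make a test function small in $L^2$. The absolute value of the resulting function lives on a quotient of smaller dimension, where the remaining places equidistribute by induction.

Induction through central characters comes from the theory of nilflows [Fu, GT], and the commutator identity in §5 is the one in Kirillov's lemma. Splitting off finitely many primes is in the spirit of Daboussi's work on multiplicative functions. The passage from equidistribution to counting follows [DRS, GO]. The volume computation follows [CT1, CT2], and the sum over fibres in (2) has the form proposed in [BT].

## 2. Geometry

We use the following standard facts about unipotent $F$-groups $G'\subset G''$.

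- They are connected, and their rational points are Zariski dense.
- The quotient $V=G'\backslash G''$ is an affine space, and $G''\to V$ has a regular section. In particular, $V(R)=G'(R)\backslash G''(R)$ for every $F$-algebra $R$.
- Nowhere vanishing top forms on $V$ are invariant and unique up to scalars.
- The space $[G'']=G''(F)\backslash G''(\mathbb A)$ is compact, of Tamagawa volume $1$.

For $\varphi\in C([G''])$, define a function on $V(\mathbb A)$ by $\varphi^{G'}(G'g)=\int_{[G']}\varphi(hg)\,dh$. If $\varphi\ge0$ and $\Psi\ge0$ is Borel on $V(\mathbb A)$, unfolding gives
$$\int_{[G'']}\varphi(g)\sum_{x\in V(F)}\Psi(xg)\,dg=\int_{V(\mathbb A)}\Psi\,\varphi^{G'}. \tag{3}$$

Let $\sigma=(e,Z)$ be a type, and let $I$ be the support of $e$. Local equations $z_\alpha$ of $D_\alpha$, for $\alpha\in I$, form a regular system of parameters of the local ring $\mathcal O_{X,Z}$. Let $\nu_\sigma$ be the monomial valuation with $\nu_\sigma(z_\alpha)=e_\alpha$. Thus $f\in\mathcal O_{X,Z}$ satisfies $\nu_\sigma(f)\ge j$ exactly when it lies in the ideal generated by the monomials $z^k$ with $\langle e,k\rangle\ge j$.

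This valuation does not depend on the choice of equations. It is $G(F)$-invariant, since the connected group $G$ preserves $Z$ and each $D_\alpha$. By definition, each nonzero $f\in F[U]$ is a finite sum
$$f=\sum_{k\in\mathbb Z^I,\ \langle e,k\rangle\ge\nu_\sigma(f)}c_kz^k,\qquad c_k\in\mathcal O_{X,Z}, \tag{4}$$
in which $c_{k^0}$ is a unit for some $k^0$ with $\langle e,k^0\rangle=\nu_\sigma(f)$.

**Lemma 4** (cf. [HT]). *We have $\nu_\sigma(f)\le0$ for all nonzero $f\in F[U]$. Moreover, $\lambda_\alpha\ge1$ and $\rho_\alpha\ge1$.*

*Proof.* The $G(F)$-translates of $f$ span a finite-dimensional representation of $G$, on which $\nu_\sigma\ge\nu_\sigma(f)$. It has a nonzero fixed vector, which is a constant function. Hence $0\ge\nu_\sigma(f)$.

In particular $\operatorname{ord}_{D_\alpha}f\le0$. The $D_\alpha$ form a basis of $\operatorname{Pic}X$, since $U$ is an affine space, and this inequality shows that they generate the effective cone. Big classes lie in its interior, so $\lambda_\alpha\ge1$.

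Choose $n$ vector fields from $\operatorname{Lie}G$ that are independent at $x_0$. They are tangent to each $D_\alpha$, so their wedge product $\Xi$ vanishes there. Thus $0\ge\operatorname{ord}_{D_\alpha}\omega(\Xi)\ge1-\rho_\alpha$. ∎

It follows that $0<a<\infty$. Put
$$\kappa(\sigma)=a\lambda(\sigma)-\mu(\sigma)=\sum e_\alpha\kappa_\alpha.$$
On $\mathfrak M$ we have $\kappa\ge1$, with equality exactly on $\mathfrak C$. By (1), $\lambda(\sigma)\ll\kappa(\sigma)$, and the number of types with $\kappa(\sigma)\le t$ is bounded by a polynomial in $t$. So $\mathfrak C$ is finite, and there is $\varepsilon_0>0$ with
$$\kappa(\sigma)\ge1+\varepsilon_0\qquad(\sigma\in\mathfrak M\setminus\mathfrak C). \tag{5}$$
For these non-critical types, the difference $a-(1+\mu(\sigma))/\lambda(\sigma)=(\kappa(\sigma)-1)/\lambda(\sigma)$ is bounded away from zero. Hence $\mathfrak C\neq\varnothing$.

**Lemma 5.** *There is an $F$-subgroup $G_0\subset P\subset G$ such that $W=P\backslash G$ satisfies*
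$$F[W]=\{f\in F[U]:\nu_\sigma(f)\ge0\text{ for all }\sigma\in\mathfrak C\}.$$

*Proof.* Call the right side $\Gamma$. This subalgebra is $G(F)$-stable, hence $G$-stable. Let $P$ be the stabilizer of the functional $f\mapsto f(x_0)$ on $\Gamma$. Two geometric points $x_0g$ and $x_0g'$ give the same functional exactly when $Pg=Pg'$.

So $\Gamma\subset F[W]$, and $\Gamma$ separates the geometric points of $W$. By noetherianity, finitely many of its elements already do so. In characteristic zero an injective morphism is birational onto its image, so $\operatorname{Frac}\Gamma=F(W)$. By Lemma 4, each critical $\nu_\sigma$ vanishes on $\Gamma\setminus\{0\}$, and hence on $F(W)^\times$. Therefore $F[W]\subset\Gamma$. ∎

Let $\pi:U\to W$ be the projection, $w_0=\pi(x_0)$, and $U_0=x_0P$. Choose a section $\gamma:W\to G$ with $\gamma(w_0)=1$. It gives an isomorphism
$$U_0\times W\cong U,\qquad(y,w)\mapsto y\gamma(w), \tag{6}$$
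under which $\omega=\omega_{w_0}\wedge\omega_W$. All integrals on $U$, $U_0$ and $W$ use these forms.

## 3. Local estimates

Let $S$ be a finite set of places containing the archimedean ones and those ramified over $\mathbb Q$. Enlarge it so that the following hold over $\mathcal O_{F,S}$.

- The variety $X$ is smooth and projective, and the boundary has relative strict normal crossings.
- Distinct components of each $\bigcap_{\alpha\in I}D_\alpha$ have disjoint closures.
- The groups, their actions, $\gamma$, the isomorphism (6), the volume forms and the identifications with affine spaces all extend. The group $G$ preserves the boundary strata.
- For $v\notin S$, the metric comes from the model, and $\delta_v$ is the indicator function in §1.2.

For $v\notin S$, put $K_v=G(\mathcal O_v)$. Let $\Omega_{v,\sigma}\subset U(F_v)$ be the set of points of type $\sigma$. Also put $\Omega_{v,0}=U(\mathcal O_v)$ and $\lambda(0)=0$. These sets are compact, open and $K_v$-stable, and $H_v=q^{\lambda(\sigma)}$ on $\Omega_{v,\sigma}$.

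Call a measure on the discrete group $F_v/\mathcal O_v$ **periodic** if it is invariant under translation by $\varpi^{-1}\mathcal O_v/\mathcal O_v$. Let $r_v(\sigma)$ be the number of places of $F_\sigma$ of degree one over $v$.

**Lemma 6.** *Let $\sigma=(e,Z)$ be a type and $0\ne f\in F[U]$.*

(a) *Uniformly in $\sigma$ and $v\notin S$, we have $\operatorname{vol}\Omega_{v,\sigma}=q^{\mu(\sigma)}\big(r_v(\sigma)+O(q^{-1/2})\big)$.*

(b) *If $\nu_\sigma(f)\ge0$, the subset of $\Omega_{v,\sigma}$ where $f\notin\mathcal O_v$ has volume $O_{f,\sigma}(q^{\mu(\sigma)-1})$.*

(c) *Suppose $\nu_\sigma(f)<0$, $r_v(\sigma)\ge1$, and $q$ is large. Under the normalized measure on $\Omega_{v,\sigma}$, the distribution of $f\bmod\mathcal O_v$ is within $O_{f,\sigma}(1/q)$, in total variation, of a periodic probability measure.*

*Proof.* Let $Z^\circ=Z\setminus\bigcup_{\alpha\notin I}D_\alpha$. At a point of $Z^\circ(k_v)$, complete local equations $(z_\alpha)_{\alpha\in I}$ to a coordinate system by functions $z'$. These coordinates identify the residue disc with $(\varpi\mathcal O_v)^n$, and $|\omega|_v=\prod|z_\alpha|_v^{-\rho_\alpha}\,dz\,dz'$. Inside this disc, $\Omega_{v,\sigma}$ is given by
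$$z_\alpha=\varpi^{e_\alpha}t_\alpha,\qquad t\in(\mathcal O_v^\times)^I.$$
Its measure is a constant multiple of $dt\,dz'$, with total mass $(1-1/q)^{|I|}q^{\mu(\sigma)-\dim Z}$. The Lang–Weil estimate gives
$$\#Z^\circ(k_v)=q^{\dim Z}\big(r_v(\sigma)+O(q^{-1/2})\big).$$
There are only finitely many $Z$, so (a) follows.

Now spread out (4). After discarding $O(q^{\dim Z-1})$ discs, we may assume that the $z_\alpha$ in (4) are the local equations just used, that each $c_k$ lies in $\mathcal O_v[[z,z']]$, and that $c_{k^0}$ is a unit. The discarded volume is $O(q^{\mu(\sigma)-1})$. This proves (b).

For (c), put $d=-\nu_\sigma(f)\ge1$. By (a), the discarded proportion is $O(1/q)$. Fix one of the remaining discs, and fix $z'$. Then
$$\varpi^df=g_0(t)+\varpi g_1(t),\qquad g_0(t)=\sum_{\langle e,k\rangle=-d}c_k(0)t^k,$$
where $g_1:(\mathcal O_v^\times)^I\to\mathcal O_v$ is $1$-Lipschitz. The reduction $\bar g_0$ is a nonzero Laurent polynomial of bounded degree. Any such polynomial vanishes on a proportion $O(1/q)$ of $(k_v^\times)^I$.

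Suppose $d=1$. Then $f\bmod\mathcal O_v$ is determined by $\bar g_0(\bar t)$. For $u\in k_v^\times$ we have $\bar g_0((u^{e_\alpha}\bar t_\alpha)_\alpha)=u^{-1}\bar g_0(\bar t)$, so all nonzero values are equally likely. The distribution is therefore within $O(1/q)$ of the uniform one on $\varpi^{-1}\mathcal O_v/\mathcal O_v$.

Suppose $d\ge2$. Choose $\alpha$ with $k^0_\alpha\ne0$. For large $q$, the residue characteristic does not divide $k^0_\alpha$, so $\partial\bar g_0/\partial t_\alpha\ne0$. Discard the residue classes of $t$ on which this derivative vanishes. On any other class, fix all variables except $t_\alpha$.

The map $t_\alpha\mapsto\varpi^df$ is then an isometry between two cosets of $\varpi\mathcal O_v$, hence a measure-preserving bijection. So $f$ is uniformly distributed on a coset of $\varpi^{1-d}\mathcal O_v\supset\varpi^{-1}\mathcal O_v$. Integrating over the other variables and summing over the discs proves (c). ∎

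Put $\Omega'_{v,\sigma}=\Omega_{v,\sigma}\cap U_0(F_v)$. Since $\gamma(W(\mathcal O_v))\subset K_v$, the isomorphism (6) gives
$$\Omega_{v,\sigma}\cap\pi^{-1}(W(\mathcal O_v))=\Omega'_{v,\sigma}\times W(\mathcal O_v). \tag{7}$$
Thus $\operatorname{vol}\Omega'_{v,\sigma}\le\operatorname{vol}\Omega_{v,\sigma}$, and both equal $1$ for $\sigma=0$. By Lemma 5, we may apply Lemma 6(b) to the coordinates of $W$ when $\sigma$ is critical. This gives
$$\operatorname{vol}\Omega'_{v,\sigma}=\operatorname{vol}\Omega_{v,\sigma}+O(q^{\mu(\sigma)-1})\qquad(\sigma\in\mathfrak C). \tag{8}$$

## 4. Volumes

Write $M(B)=B^a(\log B)^{b-1}$. For a finite set $T\supset S$, a subscript $T$ denotes a product over $v\in T$, and a superscript $T$ denotes a (restricted) product over $v\notin T$. Put
$$I_v(s)=\int_{U(F_v)}\delta_vH_v^{-s},\qquad J_v(s)=\int_{U_0(F_v)}\delta_vH_v^{-s},$$
$$V^T(B)=\int_{U(\mathbb A^T)}\delta^T1_{H^T\le B},\qquad V_0^T(B)=\int_{U_0(\mathbb A^T)}\delta^T1_{H^T\le B}.$$

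Each $I_v(a)$ is finite. Indeed, locally on the compact space $X(F_v)$, the density $H_v^{-a}|\omega|_v$ is comparable to $\prod|z_\alpha|_v^{\kappa_\alpha-1}$, which is integrable by (1). Also, each $H_v$ is bounded away from zero, because $s_L$ is a regular section.

**Lemma 7.** *We have $V^T(B)\sim C^TM(B)$ and $V_0^T(B)\sim C_0^TM(B)$, where*
$$C^T=\Theta\Lambda_T\prod_{v\notin T}\Lambda_vI_v(a),\qquad C_0^T=\Theta\Lambda_T\prod_{v\notin T}\Lambda_vJ_v(a).$$
*Both products converge absolutely and are positive.*

*Proof.* For $v\notin S$, Lemma 6(a) gives
$$I_v(s)=1+\sum_{\sigma\in\mathfrak M}\big(r_v(\sigma)+O(q^{-1/2})\big)q^{-\kappa(\sigma)-(s-a)\lambda(\sigma)}.$$
Use (5), the bound $\lambda\ll\kappa$, and the polynomial bound on the number of types. For some $\eta>0$, the function $I_v$ is holomorphic on $\Re s>a-\eta$ and satisfies there
$$I_v(s)=1+\sum_{\sigma\in\mathfrak C}r_v(\sigma)q^{-1-(s-a)\lambda(\sigma)}+O(q^{-1-\eta}).$$
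By (7) and (8), the same holds for $J_v$. It also holds for the Euler factor at $v$ of
$$\prod_{\sigma\in\mathfrak C}\zeta_{F_\sigma}\big(1+(s-a)\lambda(\sigma)\big).$$
Hence each of $\prod_{v\notin T}I_v$ and $\prod_{v\notin T}J_v$ equals this zeta product times an absolutely convergent Euler product that is holomorphic on $\Re s>a-\eta$. The latter is positive at $s=a$, because $I_v(a)\ge J_v(a)\ge1$.

Both are ordinary Dirichlet series with non-negative coefficients. Delange's theorem [D] states that if such a series converges for $\Re s>a>0$ and equals $g(s)(s-a)^{-b}$, with $g$ holomorphic near $\Re s\ge a$ and $g(a)>0$, then its summatory function is asymptotic to $g(a)M(B)/(a(b-1)!)$. This gives the lemma. ∎

Since $V^T$ vanishes on $(0,1)$, we obtain, for each $h_0>0$,
$$V_0^T(B/h)\le V^T(B/h)\ll_{T,h_0}h^{-a}M(B)\qquad(B\ge2,\ h\ge h_0). \tag{9}$$

## 5. Equidistribution

Embed $U_0(\mathbb A^T)$ in $U_0(\mathbb A)$ by placing $x_0$ at the places of $T$. Define a positive measure on $[P]$, of mass $V_0^T(B)$, by
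$$m_B^T(\varphi)=\int_{U_0(\mathbb A^T)}\delta^T(y)\,1_{H^T(y)\le B}\,\varphi^{G_0}(y)\,dy.$$

**Proposition 8.** *For every finite $T\supset S$ and every $\varphi\in C([P])$,*
$$\lim_{B\to\infty}\frac{m_B^T(\varphi)}{M(B)}=C_0^T\int_{[P]}\varphi.$$

*Proof.* We prove this for functions pulled back from $[Q]$, where $Q$ runs over the quotient groups of $P$. We use induction on $\dim Q$, **for all $T$ simultaneously**. The case $Q=1$ is Lemma 7. Write $R_g\varphi(p)=\varphi(pg)$, and $R_\theta=\int R_g\,d\theta(g)$ for a compactly supported probability measure $\theta$.

*Step 1: reduction to a central character.* Let $A$ be the centre of $Q$, a nonzero vector group. The compact abelian group $[A]$ acts on $[Q]$, so its eigenfunctions span a dense subspace of $C([Q])$. Averaging an eigenfunction over $\prod_{v\notin T'}P(\mathcal O_v)$, for large $T'$, approximates it uniformly and preserves its character.

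The masses $m_B^T(1)/M(B)$ are bounded. We may therefore assume that $\varphi$ is $P(\mathcal O_v)$-invariant for almost all $v$ and has central character $\psi\circ\xi$, where $\xi:A\to\mathbb G_a$ is $F$-linear.

If $\ker\xi\ne0$, then $\varphi$ descends to $[Q/\ker\xi]$, and induction applies. So assume that $\xi$ is an isomorphism, and use it to identify $A$ with $\mathbb G_a$. Then $\int\varphi=0$. Let $\mathcal H$ be the space of continuous functions on $[Q]$ with central character $\psi$. For $\phi\in\mathcal H$, the function $|\phi|$ descends to $[Q/A]$. By induction, for every finite $T'\supset S$,
$$\limsup_{B\to\infty}\frac{|m_B^{T'}(\phi)|}{M(B)}\le C_0^{T'}\|\phi\|_1\le C_0^{T'}\|\phi\|_2. \tag{10}$$

*Step 2: a contraction criterion.* Call a probability measure $\beta$ on $F_v/\mathcal O_v$ **diffuse** if
$$\Big|\sum_t\beta(t)\psi_v(t)\Big|\le\frac12\qquad\text{and}\qquad\max_t\beta(t)\le\frac14.$$
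For a periodic probability measure, the first quantity is $0$ and the second is at most $1/q$. So a probability measure within $O(1/q)$ of a periodic one is diffuse for large $q$.

We claim that there is a nontrivial $F$-homomorphism $\ell:P\to\mathbb G_a$ with the following property at almost all $v$. If $\phi\in\mathcal H$ is $P(\mathcal O_v)$-invariant, and $\theta$ is a compactly supported probability measure on $P(F_v)$ under which $\ell\bmod\mathcal O_v$ has a diffuse distribution $\beta$, then
$$\|R_\theta\phi\|_2\le\tfrac12\|\phi\|_2. \tag{11}$$

If $Q=A$, take $\ell$ to be the quotient map. Then $R_g\phi=\psi_v(\ell(g))\phi$, and (11) is immediate.

Otherwise, choose a non-central element $N$ of the second centre of $\operatorname{Lie}Q$. For $g\in P$, put
$$\ell(g)=\operatorname{Ad}(g)N-N\in\operatorname{Lie}A=\mathbb G_a.$$
This is a nontrivial homomorphism. With $n_t=\exp(tN)$, we have $gn_t=n_t\,g\cdot\exp(t\ell(g))$ in $Q$, and the last factor is central. For almost all $v$ and all $t\in\mathcal O_v$, the element $n_t$ lifts to $P(\mathcal O_v)$, so it fixes $\phi$. Hence, for $g\in P(F_v)$,
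$$\langle R_g\phi,\phi\rangle=\langle R_{gn_t}\phi,R_{n_t}\phi\rangle=\psi_v(t\ell(g))\langle R_g\phi,\phi\rangle\qquad(t\in\mathcal O_v).$$
Thus $\langle R_g\phi,\phi\rangle=0$ unless $\ell(g)\in\mathcal O_v$. It follows that
$$\|R_\theta\phi\|_2^2=\iint\langle R_{g'^{-1}g}\phi,\phi\rangle\,d\theta(g)\,d\theta(g')\le\sum_t\beta(t)^2\,\|\phi\|_2^2\le\tfrac14\|\phi\|_2^2.$$
This proves the claim.

*Step 3: diffuse lifts.* For $v\notin S$ and $\tau\in\mathfrak M\cup\{0\}$ with $\Omega'_{v,\tau}\ne\varnothing$, choose a compactly supported probability measure $\theta_{v,\tau}$ on $P(F_v)$ whose image under $g\mapsto x_0g$ is the normalized measure on $\Omega'_{v,\tau}$. Such a lift exists because $P\to U_0$ has a section.

We claim that there is a critical type $\sigma$ such that, for almost all $v$ with $r_v(\sigma)\ge1$, the lift $\theta_{v,\sigma}$ can be chosen to make $\ell\bmod\mathcal O_v$ diffuse. For such $v$, the set $\Omega'_{v,\sigma}$ is non-empty by Lemma 6(a) and (8).

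Suppose first that $\ell|_{G_0}$ is nontrivial. Then $\ell:G_0(F_v)\to F_v$ is surjective. Take any critical $\sigma$. Convolve $\theta_{v,\sigma}$ on the left with a finitely supported probability measure on $G_0(F_v)$ under which $\ell\bmod\mathcal O_v$ is uniform on $\varpi^{-1}\mathcal O_v/\mathcal O_v$. The result is still a lift, and the distribution of $\ell\bmod\mathcal O_v$ is now periodic.

Suppose instead that $\ell|_{G_0}$ is trivial. By (6), the formula $f(x_0p\gamma(w))=\ell(p)$ defines a function $f\in F[U]$. It is non-constant on $U_0$, so $f\notin F[W]$. By Lemma 5, $\nu_\sigma(f)<0$ for some critical $\sigma$. By (7) and (8), the distribution of $\ell$ under $\theta_{v,\sigma}$ is within $O(1/q)$ of that of $f$ on $\Omega_{v,\sigma}$. Lemma 6(c) now proves the claim.

*Step 4: conclusion.* Let $\mathcal E$ be the set of places $v\notin T$ with $r_v(\sigma)\ge1$ at which Steps 2 and 3 apply and $\varphi$ is $P(\mathcal O_v)$-invariant. Only finitely many places with $r_v(\sigma)\ge1$ are excluded. The pole of $\zeta_{F_\sigma}$ at $1$ therefore gives $\sum_{v\in\mathcal E}q_v^{-1}=\infty$.

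Fix a finite set $E\subset\mathcal E$. For a tuple $\tau=(\tau_v)_{v\in E}$ of indices as in Step 3, put
$$w_\tau=\prod_{v\in E}\operatorname{vol}\Omega'_{v,\tau_v},\qquad h_\tau=\prod_{v\in E}q_v^{\lambda(\tau_v)},\qquad\varphi_\tau=\Big(\prod_{v\in E}R_{\theta_{v,\tau_v}}\Big)\varphi.$$
Splitting the defining integral according to the types at the places of $E$ gives the exact identity
$$m_B^T(\varphi)=\sum_\tau w_\tau\,m_{B/h_\tau}^{T\cup E}(\varphi_\tau). \tag{12}$$

Operators at different places commute. Each has $L^2$-norm at most $1$, preserves $\mathcal H$, and preserves invariance at the other places. So $\varphi_\tau\in\mathcal H$, and (11) gives
$$\|\varphi_\tau\|_2\le2^{-\#\{v\in E:\ \tau_v=\sigma\}}\|\varphi\|_2.$$

Divide (12) by $M(B)$. By (9), the terms are dominated by a constant times $w_\tau h_\tau^{-a}$, and $\sum_\tau w_\tau h_\tau^{-a}=\prod_{v\in E}J_v(a)<\infty$. We may therefore apply (10) term by term. Put
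$$p_v=\frac{q_v^{-a\lambda(\sigma)}\operatorname{vol}\Omega'_{v,\sigma}}{J_v(a)}.$$
Since $C_0^T=C_0^{T\cup E}\prod_{v\in E}J_v(a)$, we get
$$\limsup_{B\to\infty}\frac{|m_B^T(\varphi)|}{M(B)}\le C_0^{T\cup E}\sum_\tau w_\tau h_\tau^{-a}\|\varphi_\tau\|_2\le C_0^T\|\varphi\|_2\prod_{v\in E}\Big(1-\frac{p_v}2\Big).$$
As $\sigma$ is critical, Lemma 6(a) and (8) give $p_v\gg1/q_v$ on $\mathcal E$. So the last product tends to $0$ as $E$ exhausts $\mathcal E$. This completes the induction. ∎

## 6. Proof of Theorem 1

Until Step 4, assume that for each $v\in S$ the weight $\delta_v$ extends to a strictly positive continuous function on $X(F_v)$.

*Step 1: approximate invariance.* Each $D_\alpha$ is $G$-stable, so $L$ has a linearization for which $s_L$ is invariant. The ratio $H_v(x)/H_v(xg)$ is the norm of the resulting isomorphism $L_x\to L_{xg}$. It therefore extends to a positive continuous function on $X(F_v)\times G(F_v)$.

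By compactness, for each $\varepsilon>0$ there is an open neighbourhood $\mathcal N=\mathcal N_S\times K^S$ of $1$ in $G(\mathbb A)$ such that
$$\frac{H(ug)}{H(u)},\ \frac{\delta_S(ug)}{\delta_S(u)}\in[e^{-\varepsilon},e^\varepsilon],\qquad\delta^S(ug)=\delta^S(u) \tag{13}$$
for all $u\in U(\mathbb A)$ and $g\in\mathcal N$.

For $w\in W(F_v)$, put
$$\Phi_v(w)=\Lambda_v\int_{U_w(F_v)}\delta_vH_v^{-a}|\omega_w|_v.$$
Its integral over $W(F_v)$ is $\Lambda_vI_v(a)<\infty$. Translation by $G(F_v)$ respects the fibre measures, so $\Phi_v(wg)$ and $\Phi_v(w)$ are comparable for $g$ near $1$. If $\Phi_v$ were infinite at one point, it would be infinite on an open set. Hence it is finite everywhere.

For $v\notin S$, it equals $\Lambda_vJ_v(a)$ on $W(\mathcal O_v)$. By Lemma 7, the product $\Phi=\prod_v\Phi_v$ converges on $W(\mathbb A)$. By (13),
$$e^{-(1+a)\varepsilon}\Phi(w)\le\Phi(wg)\le e^{(1+a)\varepsilon}\Phi(w)\qquad(g\in\mathcal N). \tag{14}$$

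*Step 2: the limit of height balls.* Let $\varphi\in C([G])$ be non-negative and $K^S$-invariant. We claim that
$$\lim_{B\to\infty}\frac1{M(B)}\int_{U(\mathbb A)}\delta\,1_{H\le B}\,\varphi^{G_0}=\Theta\int_{W(\mathbb A)}\Phi\,\varphi^P. \tag{15}$$
The right side is finite, since $\int\Phi=\prod_v\Lambda_vI_v(a)$.

Fix $T\supset S$, and let $\mathcal W_T=W(F_T)\times\prod_{v\notin T}W(\mathcal O_v)$. For $u\in U(F_T)$, use a section to write $u=x_0g_u$ with $g_u\in G(F_T)$. Define $\varphi_u\in C([P])$ by $\varphi_u(p)=\varphi(pg_u)$. By (6) and $K^T$-invariance, the part of the integral over $U(\mathbb A)$ lying above $\mathcal W_T$ equals
$$\int_{U(F_T)}\delta_T(u)\,m^T_{B/H_T(u)}(\varphi_u)\,du.$$
Divide by $M(B)$. By Proposition 8, (9) and dominated convergence, the result tends to
$$C_0^T\int_{U(F_T)}\delta_T(u)H_T(u)^{-a}\varphi^P(w_0g_u)\,du=\Theta\int_{\mathcal W_T}\Phi\,\varphi^P.$$

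The remaining part is at most
$$\|\varphi\|_\infty\int_{U(F_T)}\delta_T(u)\,(V^T-V_0^T)\big(B/H_T(u)\big)\,du.$$
After division by $M(B)$, this bound tends to
$$\|\varphi\|_\infty\,\Theta\Big(\prod_v\Lambda_vI_v(a)\Big)\Big(1-\prod_{v\notin T}\frac{J_v(a)}{I_v(a)}\Big).$$
By Lemma 7, this tends to $0$ as $T$ grows. The sets $\mathcal W_T$ exhaust $W(\mathbb A)$, so (15) follows.

*Step 3: counting.* Define functions on $[G]$ by
$$N(B,g)=\sum_{x\in U(F)}\delta(xg)1_{H(xg)\le B},\qquad \mathbf c(g)=\Theta\sum_{w\in W(F)}\Phi(wg).$$
The sum in the theorem is $N(B,1)$, and $\mathbf c(1)=c(\delta)$. Applying (3) to both sides of (15) gives
$$\frac1{M(B)}\int_{[G]}\varphi(g)N(B,g)\,dg\longrightarrow\int_{[G]}\varphi(g)\,\mathbf c(g)\,dg<\infty.$$

Choose $\varphi$ of integral $1$, supported in the image of $\mathcal N$. By (14), $c(\delta)$ is finite, and the limit is within a factor $e^{(1+a)\varepsilon}$ of it. By (13), for $g\in\mathcal N$,
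$$e^{-\varepsilon}N(e^{-\varepsilon}B,g)\le N(B,1)\le e^\varepsilon N(e^\varepsilon B,g).$$
Integrate against $\varphi$. The lower and upper limits of $N(B,1)/M(B)$ then both lie within a factor $e^{2(1+a)\varepsilon}$ of $c(\delta)$. Letting $\varepsilon\to0$ proves the asymptotic formula for these weights.

*Step 4: general weights.* On the compact space $X(F_S)$, consider the measures
$$\mathfrak t_B=\frac1{M(B)}\sum_{x\in U(F),\ H(x)\le B}\delta^S(x)\operatorname{Dirac}_x.$$
With $\delta^S$ fixed, formula (2) is the integral of $\delta_S$ against a positive measure $\mathfrak t$ carried by $U(F_S)$. This measure is finite, by the case $\delta_S=1$.

We have shown that $\mathfrak t_B\to\mathfrak t$ on products of strictly positive continuous functions. These span a dense subspace of $C(X(F_S))$ containing $1$, so $\mathfrak t_B\to\mathfrak t$ weakly. A general $\delta_S$, extended by zero, is bounded, and its discontinuities lie in the $\mathfrak t$-null set $X(F_S)\setminus U(F_S)$. The portmanteau theorem gives $\mathfrak t_B(\delta_S)\to\mathfrak t(\delta_S)$, as required.

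Finally, suppose $\delta(x)>0$ for some $x\in U(F)$. By continuity, every local factor in the term $w=\pi(x)$ of (2) is positive. The product converges absolutely, so $c(\delta)>0$. If there is no such $x$, the counting function vanishes, so $c(\delta)=0$. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 2.* Intersection multiplicities on any proper model are locally constant on $U(F_v)$. At almost all places they agree with those of §3. So each of the three conditions defines an $\mathfrak M$-weight, with $\delta_v=1$ for $v\in S_0$, and $\mathfrak M$ is proper. Local satisfiability and strong approximation on the affine space $U$ give a rational point of positive weight. Hence $c>0$.

Define $\kappa_\alpha$ using the value of $a$ displayed in the corollary. Then $\kappa_\alpha\ge1/m_\alpha$, with equality exactly on $\mathcal A_0$. Every allowed type satisfies
$$\sum e_\alpha\kappa_\alpha\ge\sum e_\alpha/m_\alpha\ge1.$$
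Equality holds throughout exactly when $e$ is supported in $\mathcal A_0$ and $\sum e_\alpha/m_\alpha=1$. Such types exist, so this identifies both $a$ and $\mathfrak C$.

For Darmon and Campana points, the critical types are those with a single nonzero entry $e_\alpha=m_\alpha$, where $\alpha\in\mathcal A_0$. The adjoint class is represented by $\Delta=\sum(\kappa_\alpha-1/m_\alpha)D_\alpha$, whose support is $\bigcup_{\alpha\notin\mathcal A_0}D_\alpha$. By Lemma 5,
$$F[W]=\bigcup_{k\ge1}H^0(X,\lfloor k\Delta\rfloor).$$
So $\pi$ is birationally the Iitaka fibration of $\Delta$. ∎

*Proof of Corollary 3.* Functorial resolution and principalization [K, Chapter 3] give a $G$-equivariant projective morphism $f:X\to Y$ that is an isomorphism over $U$, with $X$ smooth and $X\setminus U$ a strict normal crossings divisor. Apply Corollary 2 to $f^*L$ with all $m_\alpha=1$.

The effective cone is generated by the basis $(D_\alpha)$. Hence $a=\max\rho_\alpha/\lambda_\alpha$ is the least $t$ for which $tf^*L+K_X$ lies in this cone, and $b$ is the codimension of the minimal face containing $af^*L+K_X$. These are the Batyrev–Manin invariants.

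Now let $Y$ be smooth and $L=-K_Y$. The divisor $K_X-f^*K_Y$ is effective, and its support is the union of the exceptional divisors. So $a=1$, and $\mathcal A_0$ indexes the strict transforms of the boundary components of $Y$. Thus $b=\operatorname{rk}\operatorname{Pic}Y$ and $F[W]=H^0(Y,\mathcal O_Y)=F$.

The module $\operatorname{Pic}Y_{\bar F}$ is the permutation module on the geometric boundary components. Its first Galois cohomology vanishes, and its Artin $L$-function is $\prod_{\alpha\in\mathcal A_0}\zeta_{F_\alpha}$, where $F_\alpha$ is the constant field of $D_\alpha$. Peyre's cone constant is $\big((b-1)!\prod_{\alpha\in\mathcal A_0}\rho_\alpha\big)^{-1}$. Taking $s_L=\omega^{-1}$, the measure $H_v^{-1}|\omega|_v$ is his local Tamagawa measure. So (2) is Peyre's constant. ∎
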